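\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Lo}{\otimes^{\mathrm{L}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\len}{length}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Direct summands and multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Direct summand theorem, multiplicity, big Cohen--Macaulay algebra, perfectoid ring, descendability}
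\subjclass[2020]{13D22, 13H15, 14G45}

\begin{abstract}
Let $S$ be a finite extension of a noetherian ring $R$, and let $F$ be the fibre of $R\to S$ in the derived category. The direct summand theorem says that the map $F\to R$ is zero if $R$ is regular. We prove that its $e$-th tensor power is zero if $R$ is a formally unmixed local ring of multiplicity $e$. In particular $(IS\cap R)^e\subset I$ for every ideal $I$. The exponent is optimal in every dimension and every characteristic. The result holds for proper covers as well, and has a version for all noetherian local rings. In mixed characteristic, $R$ need not have a Noether normalization of degree $e$. We use instead a factorization into elements of degree one in the Witt vectors of a big Cohen--Macaulay algebra.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction.}

\subsection{}
The direct summand theorem asserts that a regular noetherian ring $R$ splits off, as a module, from each of its finite extensions. It was conjectured by M.~Hochster, who proved it for rings containing a field \cite{Ho}, and it is due to Y.~Andr\'e in general \cite{An1}. B.~Bhatt \cite{Bh2} extended it to \emph{proper covers} of $R$, that is, to proper surjective morphisms $X\to\Spec R$.

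For a proper cover $X$ of any noetherian ring $R$, form the exact triangle
\[
F_X\xrightarrow{\ \iota_X\ }R\longrightarrow \RG(X,\cO_X)\longrightarrow F_X[1]
\]
in the derived category $D(R)$. The map $\iota_X$ is the obstruction to splitting. The theorems of Andr\'e and Bhatt say that \emph{$\iota_X=0$ if $R$ is regular}.

\subsection{}
Over regular rings more is now known. Finite covers are covers for the fpqc topology \cite{An1,AF}. The absolute integral closure of an excellent regular domain is flat modulo any prime number \cite{Bh3}. There are also versions over valuation rings \cite{AD,Ly}.

Over a singular ring, $\iota_X$ is in general not zero. One can then look for elements of $R$ that annihilate it, which leads to test ideals (see \cite{MS,MSTWW,BMP} in mixed characteristic). One can also consider the derived tensor powers
\[
\iota_X^{\otimes n}\colon F_X\Lo_R\cdots\Lo_R F_X\longrightarrow R .
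\]
Bhatt and P.~Scholze showed that $\iota_X^{\otimes n}=0$ for some $n$ depending on $X$ \cite[Prop.~11.25]{BS1}: the cover is descendable in the sense of A.~Mathew \cite{Mat}. Numerical invariants of this kind are studied for birational covers in \cite{DLMV} and \cite{BDS}; the latter treats plane curves in particular.

\subsection{}\label{main}
A noetherian local ring $R$ is \emph{formally unmixed} if $\dim\hat R/\fp=\dim R$ for every associated prime $\fp$ of its completion $\hat R$. Cohen--Macaulay local rings and excellent local domains are examples. By a theorem of Nagata, such a ring is regular if and only if its Hilbert--Samuel multiplicity $e(R)$ is $1$. Our aim is to prove that
\[
\iota_X^{\otimes e(R)}=0
\]
for every formally unmixed $R$ and every proper cover $X$.

To include all noetherian rings, we set, for $R$ local,
\[
\delta(R)=\min\Big\{\sum_{i=1}^r e(\hat R/\fp_i)\ :\ \fp_1,\dots,\fp_r\in\Spec\hat R,\quad \fp_1\cdots\fp_r=0\Big\},
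\]
repetitions being allowed. This number is finite, and it is $1$ exactly when $R$ is regular. If $R$ is formally unmixed, then $\delta(R)\le e(R)$: take each minimal prime $\fp$ of $\hat R$ as many times as the length of $\hat R_\fp$. For $R$ not local, $\delta(R)$ is the supremum of the $\delta(R_\fm)$ over the maximal ideals.

\begin{thm}\label{T1}
Let $R$ be a noetherian ring and let $n\ge\delta(R)$ be an integer. For instance, $R$ may be a formally unmixed local ring and $n$ its multiplicity.
\begin{enumerate}
\item For every proper cover $X$ of $R$, one has $\iota_X^{\otimes n}=0$.
\end{enumerate}
Let moreover $S$ be an integral $R$-algebra such that $\Spec S\to\Spec R$ is surjective.
\begin{enumerate}\setcounter{enumi}{1}
\item For every $R$-algebra $C$, the $n$-th power of the kernel of $C\to C\otimes_RS$ is zero.
\item If $I\subset J$ are ideals of $R$ with $IS=JS$, then $J^n=IJ^{n-1}$. In particular $(IS\cap R)^n\subset I$.
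\end{enumerate}
\end{thm}

Assertion (1) says that $R$ is a direct summand of the cone of $\iota_X^{\otimes n}$. This cone is a successive extension of the $n$ complexes $F_X^{\otimes i}\Lo_R\RG(X,\cO_X)$, $0\le i<n$. The case $n=1$ is the theorem of Andr\'e and Bhatt.

Assertion (3) gives equations of integral dependence of degree $n$. Bounds on such degrees for tight closure, in terms of strong test ideals, go back to C.~Huneke \cite{Hu}.

For each dimension, each multiplicity and each characteristic, there is a ring for which the exponent cannot be lowered (see the appendix). Particular rings can of course do better, since singular splinters exist.

\subsection{}\label{toy}
The mechanism is easy to see for a domain $R=A[z]/(f)$, where $A=k[[x_1,\dots,x_d]]$ has characteristic $p$ and $f$ is monic of degree $e$. The absolute integral closure $A^+$ is faithfully flat over $A$ \cite{HH1}. Hence
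\[
R'=R\otimes_AA^+=A^+[z]\big/\textstyle\prod_{j=1}^e(z-\alpha_j)
\]
is faithfully flat over $R$. The $e$ ideals $(z-\alpha_j)$ have product zero. Each quotient $R'/(z-\alpha_j)$ is an absolute integral closure of $R$, so it receives any given finite extension $S$. Therefore $F_{\Spec S}\to R'$ factors through each of the $e$ ideals, and its $e$-th tensor power vanishes.

\subsection{}
This argument bounds the exponent by the degree of a Noether normalization. In equal characteristic that degree can be made equal to the multiplicity. In mixed characteristic it cannot, because $p$ has to belong to the regular subring. For example, let $\ell$ be an odd prime and $\pi^\ell=p$. The ring $\Z_p[\pi^2,\pi^3]$ has multiplicity $2$, but the only regular subring over which it is finite is $\Z_p$, and the degree is $\ell$.

We therefore view $R$ as a finite algebra over $P=W(k)[[x_1,\dots,x_d]]$, where the $x_i$ generate a reduction of the maximal ideal. The ring $P$ has one dimension too many, and $R$ is supported on a divisor $g=0$. When $R$ is birational to $P/g$, its multiplicity is the $p$-adic valuation of $g(0)$. Thus $g$ behaves like a polynomial of degree $e$ in the ``variable'' $p$.

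\subsection{}
L.~Fargues and J.-M.~Fontaine showed that such elements split into factors of degree one in the Witt vectors of a complete algebraically closed valuation ring of rank one and characteristic $p$ \cite[Th.~2.4.1]{FF}. A valuation ring is of no use here, as it is not flat over $k[[x_1,\dots,x_d]]$ when $d\geq 2$. We construct a perfect ring $T$ that is \emph{faithfully flat} over $k[[x_1,\dots,x_d]]$, and a factorization
\[
g=\xi_1\cdots\xi_e\quad\text{in } W(T),
\]
such that each $W(T)/\xi_j$ is an algebra over $(P/g)^+$ (Th.~\ref{T3}). The factors are produced one at a time. We map the divisor of the unfactored part to a perfectoid Cohen--Macaulay algebra, and the tilt of that algebra gives the next $T$. The quotients $W(T)/\xi_j$ then replace the quotients $R'/(z-\alpha_j)$ of \ref{toy}.

\subsection{}
This leads to the following statement, from which Th.~\ref{T1} is deduced.

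\begin{thm}\label{T2}
Let $R$ be a formally unmixed noetherian local ring of multiplicity $e$, and let $X$ be a proper cover of $R$. There are a faithfully flat $R$-algebra $R'$ and ideals $\fn_1,\dots,\fn_e$ of $R'$ such that
\[
\fn_1\cdots\fn_e=0
\]
and each map $R\to R'/\fn_j$ factors through $R\to\RG(X,\cO_X)$ in $D(R)$. If $X=\Spec S$ is finite over $R$, one can arrange that each $R\to R'/\fn_j$ extends to a ring homomorphism $S\to R'/\fn_j$.
\end{thm}

For $e=1$ and $X$ finite, this is the existence of big Cohen--Macaulay algebras, in the form given in \cite{AF}. Our proof uses that existence and several of its refinements, which are listed in \ref{inputs}. It is not an independent proof of the direct summand theorem.

\section{Preliminaries.}

\subsection{}
We begin with a standard flatness criterion.

\begin{lemma}\label{Lflat}
Let $\Lambda$ be a noetherian local ring, $I$ a proper ideal and $M$ a $\Lambda$-module. Assume that $M/IM$ is faithfully flat over $\Lambda/I$ and that $\Tor_1^\Lambda(\Lambda/I,M)=0$. Then the $I$-adic completion $\hat M$ is faithfully flat over $\Lambda$.
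\end{lemma}

\begin{proof}
Each $M/I^nM$ is flat over $\Lambda/I^n$ by the local criterion. Hence $\hat M$ is flat \cite[Tag 0912]{St}. It is faithfully flat because $\hat M/I\hat M=M/IM$.
\end{proof}

Let $(A,\fm)$ be a complete noetherian local domain. A \emph{Cohen--Macaulay $A$-algebra} is an $A$-algebra $B$, not necessarily noetherian, such that $B\neq\fm B$ and every system of parameters of $A$ is a regular sequence on $B$. If $A$ is finite over a regular local subring $\Lambda$, this holds if and only if $B$ is faithfully flat over $\Lambda$ (cf.\ \cite[6.7]{HH1}). By the lemma, the $\fm$-adic completion of $B$ is again a Cohen--Macaulay algebra. So is its $p$-adic completion if the residue characteristic is $p>0$.

We write $A^+$ for an absolute integral closure of $A$. In residue characteristic $p$, we write $\widehat{A^+}$ for its $p$-adic completion. This is $A^+$ itself if $p=0$ in $A$.

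\subsection{}\label{perf}
In this paper, a \emph{perfectoid ring} is a $p$-torsion free, $p$-adically complete $\Z_p[p^{1/p^\infty}]$-algebra $C$ such that Frobenius induces a bijection $C/p^{1/p}\to C/p$. We use the following facts (see \cite[\S3]{BMS}).

The tilt $C^\flat=\varprojlim_{\mathrm{Frob}}C/p$ is perfect. It is complete with respect to the element $t=(p,p^{1/p},\dots)$. Fontaine's map $\theta\colon W(C^\flat)\to C$ is surjective, and its kernel is generated by the nonzerodivisor $p-[t]$. If $T$ is a perfect ring of characteristic $p$, every homomorphism $W(T)\to C$ equals $\theta\circ W(\psi)$ for a unique $\psi\colon T\to C^\flat$.

\subsection{}\label{inputs}
Let $X$ be a proper cover of a noetherian ring $R$. We say that an $R$-algebra $C$ \emph{absorbs} $X$ if $R\to C$ factors through $R\to\RG(X,\cO_X)$ in $D(R)$. Equivalently, the composite $F_X\to R\to C$ is zero.

If $C$ absorbs $X$, so does every $C$-algebra. Suppose that $R_1$ is a noetherian $R$-algebra and that $X_1$ is a proper cover of $R_1$ with an $R$-morphism $X_1\to X$. Then an $R_1$-algebra that absorbs $X_1$ also absorbs $X$.

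Here are the results on which we rely. In each of them, $A$ is a complete noetherian local domain.

\begin{itemize}
\item[(A)] If $A$ has characteristic $p$, then $A^+$ is a Cohen--Macaulay $A$-algebra \cite{HH1}.
\item[(B)] Let $A\to A_1$ be a local homomorphism of complete noetherian local domains containing $\Q$. There are Cohen--Macaulay algebras $B$ over $A$ and $B_1$ over $A_1$, and a homomorphism $B\to B_1$ of $A$-algebras \cite[Th.~3.9]{HH2}.
\item[(C)] If $A$ has residue characteristic $p$, then $\widehat{A^+}$ absorbs every proper cover of $A$. Indeed, for an alteration $Y$ of $\Spec A$, the map $A^+\to\RG(Y^+,\cO_{Y^+})$ is an isomorphism after derived $p$-completion, by \cite[Th.~1.5]{Bh1} and \cite[Th.~3.1]{Bh3}.
\item[(D)] (Andr\'e's flatness lemma.) Every perfectoid ring $D$ maps to a perfectoid ring $D'$ such that $D'/p$ is faithfully flat over $D/p$ and every element of $D'$ has a compatible system of $p$-power roots \cite[Th.~7.14]{BS2}.
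\item[(E)] If $A$ has mixed characteristic, every perfectoid Cohen--Macaulay $A$-algebra maps, as an $A$-algebra, to an $A^+$-algebra that is perfectoid and Cohen--Macaulay over $A$ \cite[Lemma 4.5]{MS}.
\end{itemize}

\subsection{}
We need a substitute for (C) in characteristic zero. The use of a Rees algebra below follows L.~Ma and K.~Schwede \cite{MS}, and factorizations of this type are the subject of \cite{Sc}. We include a proof of the form that we use.

\begin{lemma}\label{L0}
Let $(A,\fm)$ be a complete noetherian local domain containing $\Q$, and let $Y$ be a proper cover of $A$. Some Cohen--Macaulay $A$-algebra absorbs $Y$.
\end{lemma}

\begin{proof}
By Chow's lemma we may assume that $Y$ is integral, projective and generically finite over $A$. We may then replace $A$ by its finite extension $\Gamma(Y,\cO_Y)$. Now $Y$ is birational to $\Spec A$, so $Y=\Proj\cR$, where $\cR$ is the Rees algebra of a nonzero ideal. The map $\iota_Y$ is the degree zero part of $\RG_{\cR_+}(\cR)\to\cR$.

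Let $d=\dim A$. The completion of $\cR$ at $\mathfrak M=\fm+\cR_+$ is equidimensional of dimension $d+1$. Its projection to $A$ factors through its quotient by some minimal prime. By (B), we obtain a map of $\cR$-algebras $\mathcal B\to B$, where $B$ is a Cohen--Macaulay $A$-algebra and $\RG_{\mathfrak M}(\mathcal B)\in D^{\ge d+1}$. We may assume that $B$ is $\fm$-adically complete.

The map $F_Y\to B$ factors through $\RG_{\cR_+}(\mathcal B)$. So $\RG_\fm(F_Y)\to B$ factors through $\RG_{\mathfrak M}(\mathcal B)$. On the other hand, $H^j(F_Y)=0$ for $j\le1$. For $j\ge2$, the module $H^j(F_Y)=H^{j-1}(Y,\cO_Y)$ is supported in codimension $\ge j$, because the fibre of $Y$ over a prime of height $h\ge1$ has dimension at most $h-1$. Therefore $\RG_\fm(F_Y)\in D^{\le d}$, and $\RG_\fm(F_Y)\to B$ is zero. Since $B$ is complete, $\Hom(F_Y,B)=\Hom(\RG_\fm(F_Y),B)$. Hence $F_Y\to B$ is zero.
\end{proof}

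\section{Factorization of the elements of $W(k)[[x_1,\dots,x_d]]$.}

\subsection{}\label{deg}
Let $k$ be a perfect field of characteristic $p$. Put
\[
P=W(k)[[x_1,\dots,x_d]],\qquad \bar P=P/p,
\]
and write $x$ for the sequence $x_1,\dots,x_d$. Let $\varphi$ be the lift of Frobenius to $P$ with $\varphi(x_i)=x_i^p$. The $p$-adic completion of $\varinjlim_\varphi P$ is $W(\bar P^{1/p^\infty})$. So for every perfect $\bar P$-algebra $T$, the ring $W(T)$ is a $P$-algebra, functorially in $T$, with $x_i\mapsto[x_i]$.

We call a $\bar P$-algebra $T$ \emph{admissible} if it is perfect, $(x)$-adically complete and faithfully flat. Then $W(T)$ is faithfully flat over $P$, by Lemma \ref{Lflat} with $I=pP$.

The $(x)$-adic completion of a perfect $\bar P$-algebra $T$ is perfect. Indeed, Frobenius identifies $T/(x_1^q,\dots,x_d^q)$ with $T/(x_1^{pq},\dots,x_d^{pq})$ for every power $q$ of $p$. By Lemma \ref{Lflat}, this completion is admissible as soon as
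\begin{equation}\label{adm}
T\ne(x)T\qquad\text{and}\qquad\Tor_1^{\bar P}(k,T)=0 .
\end{equation}

For a perfect $\bar P$-algebra $T$, let $T_\circ=T/\sqrt{(x)T}$. This is again a perfect ring. When $T$ is admissible, we say that $w\in W(T)$ \emph{has degree $n$} if its image in $W(T_\circ)$ is $p^n$ times a unit. We record four properties.

\begin{itemize}
\item[$a)$] The degree is preserved by homomorphisms of admissible algebras.
\item[$b)$] An element $g\in P$ with constant term $g(0)\neq0$ has degree $v_p(g(0))$.
\item[$c)$] If $\xi h$ has degree $n\ge1$ and $\xi$ has degree $1$, then $h$ has degree $n-1$. This is because $p$ is a nonzerodivisor in $W(T_\circ)$.
\item[$d)$] An element of degree $0$ is a unit. This is because $(x)T$ lies in the Jacobson radical of $T$ and $W(T)$ is $p$-adically complete.
\end{itemize}

\subsection{}
The following proposition splits off one factor.

\begin{prop}\label{Pstep}
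Let $g$ be a prime element of $P$ with $g(0)\ne0$ and $g\notin pP$, and put $A=P/g$. Let $T$ be admissible, and let $h\in W(T)$ be a divisor of $g$ that has degree $\ge1$. Then there are a homomorphism $T\to T'$ of admissible algebras, an element $\xi\in W(T')$ of degree $1$ that divides $h$, and a homomorphism of $P$-algebras
\[
\widehat{A^+}\longrightarrow W(T')/\xi .
\]
\end{prop}

\begin{proof}
The ring $A$ is a complete local domain of mixed characteristic and of dimension $d$. Since $g(0)\neq0$, the sequence $x$ is a system of parameters of $A$.

\smallskip\noindent
\emph{Step 1: a perfectoid Cohen--Macaulay $A$-algebra under $W(T)/h$.}
We adjoin the $p$-power roots of $h$ and divide by them, a device taken from Andr\'e \cite{An2}.

Let $D$ be the $p$-adic completion of $W(T)\otimes_{\Z_p}\Z_p[p^{1/p^\infty}]$. It is $p$-torsion free, and $D/p=T[s^{1/p^\infty}]/(s)$. So $D$ is perfectoid and $D/p$ is faithfully flat over $\bar P$. Choose $D\to D'$ as in (D). By Lemma \ref{Lflat}, $D'$ is faithfully flat over $P$. Choose compatible roots $h^{1/p^m}\in D'$, and put
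\[
C_0=\varinjlim_m\ D'/h^{1/p^m}D' .
\]
This is an $A$-algebra, since $h$ divides $g$. We claim that it is a Cohen--Macaulay $A$-algebra.

Let $y_1,\dots,y_d\in P$ lift a system of parameters of $A$. Fix $i<d$ and $m$, and put $N=D'/(y_1,\dots,y_i)D'$ and $w=h^{1/p^m}$. The sequence $y_1,\dots,y_{i+1},g$ is regular on $P$, hence on $D'$. Thus $y_{i+1}$ is a nonzerodivisor on $N$. Also $g$, and therefore its divisor $w$, is a nonzerodivisor on $N/y_{i+1}N$. So the Koszul homology $H_1(y_{i+1},w;N)$ vanishes, and $y_{i+1}$ is a nonzerodivisor on $N/wN$. This property passes to the colimit over $m$.

Since $h$ has positive degree, it is nilpotent in $W(T)/\fm_PW(T)=T/(x)T$. The $h^{1/p^m}$ are therefore nilpotent in the nonzero ring $D'/\fm_PD'$. Hence $C_0\ne\fm_AC_0$, which proves the claim.

Let $C$ be the $p$-adic completion of $C_0$. It is a Cohen--Macaulay $A$-algebra, and in particular it is $p$-torsion free. The Frobenius isomorphism $D'/p^{1/p}\to D'/p$ carries the ideal generated by all the $h^{1/p^m}$ onto the ideal generated by the same elements. So $C$ is perfectoid.

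By (E), there is a map of $A$-algebras $C\to C'$, where $C'$ is a perfectoid $A^+$-algebra that is Cohen--Macaulay over $A$. As $C'$ is $p$-adically complete, we obtain homomorphisms of $P$-algebras
\begin{equation}\label{two}
W(T)/h\longrightarrow C'\longleftarrow\widehat{A^+}.
\end{equation}

\smallskip\noindent
\emph{Step 2: tilting.}
Let $U=(C')^\flat$, let $t=(p,p^{1/p},\dots)\in U$, and put $\xi=p-[t]$. By \ref{perf}, the map $W(T)\to C'$ is the composite of $\theta$ with the map $W(T)\to W(U)$ induced by a homomorphism $T\to U$. This makes $U$ a perfect $\bar P$-algebra, and $\theta$ gives an isomorphism of $P$-algebras $W(U)/\xi\cong C'$. Since $\theta(h)=0$, the element $\xi$ divides $h$ in $W(U)$. It therefore divides $g$.

\smallskip\noindent
\emph{Step 3: $t$ is nilpotent modulo $(x)U$.}
Write $g(0)=p^nu$ with $u\in W(k)^\times$, and let $\bar u\in k^\times$ be the class of $u$. The $[x_i]$ vanish in $W(U_\circ)$. So in this ring we have
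\[
p^nu=(p-[t])\,w,\qquad w=\sum_{i\ge0}[w_i]\,p^i,\quad w_i\in U_\circ .
\]
In $W(U_\circ[1/t])$ the element $p-[t]$ is a unit, congruent to $-[t]$ modulo $p$. Comparing the coefficients of $p^n$ in $w=p^nu\,(p-[t])^{-1}$ gives $tw_n+\bar u=0$ in $U_\circ[1/t]$. Hence $t^M(tw_n+\bar u)=0$ in $U_\circ$ for some $M$.

Now $U$ is $t$-adically complete, so $t$ lies in the Jacobson radical of $U_\circ$. Thus $tw_n+\bar u$ is a unit, and $t^M=0$ in $U_\circ$. This means that $t\in\sqrt{(x)U}$.

\smallskip\noindent
\emph{Step 4: $U$ satisfies \eqref{adm}.}
The ring $U/(x)U=W(U)/\fm_PW(U)$ surjects onto $C'/\fm_AC'$, so it is not zero.

Let $K$ be the Koszul complex of $p,x_1,\dots,x_d$ on $W(U)$. Then $H_i(K)=\Tor_i^{\bar P}(k,U)$. Since $\xi$ is a nonzerodivisor, $K/\xi K$ is the cone of multiplication by $\xi$ on $K$. It is also the Koszul complex of $p,x_1,\dots,x_d$ on $C'$. The sequence $x$ is regular on $C'$, so $H_2(K/\xi K)=0$. Therefore $\xi$ is injective on $H_1(K)$.

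But $H_1(K)$ is killed by $p$ and by the $x_i$. So $\xi$ acts on it as $-t$, and this action is nilpotent by Step 3. Hence $H_1(K)=0$.

\smallskip
We now let $T'$ be the $(x)$-adic completion of $U$. It is admissible by Step 4. The image of $\xi$ in $W(T')$ divides $h$ by Step 2, and it has degree $1$ by Step 3. Finally, \eqref{two} gives the homomorphism $\widehat{A^+}\to C'=W(U)/\xi\to W(T')/\xi$.
\end{proof}

\subsection{}
Iterating, we obtain a complete factorization.

\begin{thm}\label{T3}
Let $G$ be a finite set of prime elements of $P$ with nonzero constant terms. There is an admissible algebra $T$ with the following property. Each $g\in G$ factors in $W(T)$ as
\[
g=\xi_1\cdots\xi_n,\qquad n=v_p(g(0)),
\]
and for each $j$ there is a homomorphism of $P$-algebras $\widehat{(P/g)^+}\to W(T)/\xi_j$.
\end{thm}

\begin{proof}
If the conclusion holds for $g$ and $T$, it holds for $g$ and any admissible algebra to which $T$ maps. So we may treat the elements of $G$ in turn.

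We start with the $(x)$-adic completion $T$ of $\bar P^+$, which is admissible by (A). If $gP=pP$, then $n=1$ and we take $\xi_1=g$.

Suppose that $g\notin pP$. Assume that we have found $g=\xi_1\cdots\xi_j\,h$ in $W(T)$, with $0\le j<n$, where the $\xi_i$ have degree $1$ and admit the required homomorphisms. By \ref{deg} $b)$ and $c)$, the element $h$ has degree $n-j\geq1$. Prop.~\ref{Pstep} provides a new $T$ and a factor $\xi_{j+1}$ of $h$. After $n$ steps the remaining factor has degree $0$. It is a unit by \ref{deg} $d)$, and we incorporate it in $\xi_1$.
\end{proof}

\section{Application to covers of unmixed rings.}

In this section we prove Th.~\ref{T2}. Let $d=\dim R$.

\subsection{}
We may assume that $R$ is complete and that its residue field $k$ is algebraically closed.

Indeed, the assertion descends from any faithfully flat local extension of the same multiplicity, so we may first complete $R$. Let $V=k$ if $k$ has characteristic $0$, and let $V$ be a Cohen ring of $k$ otherwise. A system of parameters makes $R$ a finite algebra over $P_0=V[[x_1,\dots,x_d]]$, with the same residue field. Choose a local map $V\to V_1$ lifting $k\to\bar k$, where $V_1$ is $\bar k$ or $W(\bar k)$ respectively. Put $P_1=V_1[[x_1,\dots,x_d]]$ and $R_1=R\otimes_{P_0}P_1$.

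Then $R_1$ is complete, local and flat over $R$, with $R_1/\fm_RR_1=\bar k$. So $e(R_1)=e$. Each associated prime $\fq$ of the $P_0$-module $R$ has $\dim P_0/\fq=d$, and is therefore zero or principal. Hence $P_1/\fq P_1$ is Cohen--Macaulay of dimension $d$. By flatness, the associated primes of the $P_1$-module $R_1$ are those of these rings $P_1/\fq P_1$. Thus $R_1$ is formally unmixed.

\subsection{}
Choose $x_1,\dots,x_d\in R$ generating a reduction of the maximal ideal. Put
\[
P=k[[x_1,\dots,x_d]]\ \text{ if }\operatorname{char}k=0,\qquad P=W(k)[[x_1,\dots,x_d]]\ \text{ if }\operatorname{char}k=p .
\]
Then $R$ is a finite $P$-algebra with the same residue field. Let $\Sigma$ be the set of primes of $P$ lying under the minimal primes of $R$. For $\fq\in\Sigma$, the sequence $x$ is a system of parameters of $P/\fq$. Let $n_\fq$ be the multiplicity of $P/\fq$ with respect to $(x)$.

If $\operatorname{char}k=0$, then $\Sigma=\{0\}$ and $n_0=1$. If $\operatorname{char}k=p$, each $\fq\in\Sigma$ is generated by a prime element $g$, possibly $g=p$. In that case $g(0)\ne0$ and
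\[
n_\fq=\len P/(g,x)=v_p(g(0)).
\]
In both cases the associativity formula reads
\begin{equation}\label{assoc}
e=\sum_{\fq\in\Sigma}\ n_\fq\sum_{\fp\mid\fq}\len(R_\fp)\,[\kappa(\fp):\kappa(\fq)],
\end{equation}
where $\fp$ runs through the minimal primes of $R$ over $\fq$.

\subsection{}\label{choice}
For each $\fq\in\Sigma$, choose a finite normal extension $K_\fq$ of $\kappa(\fq)$ into which all the fields $\kappa(\fp)$, $\fp\mid\fq$, embed. Let $A_\fq$ be the integral closure of $P/\fq$ in $K_\fq$. It is a complete local domain, finite over $P/\fq$.

Let $E_\fq$ be the set of homomorphisms of $P$-algebras $\sigma\colon R\to A_\fq$. Its elements correspond to pairs consisting of a prime $\fp\mid\fq$ and a $\kappa(\fq)$-embedding $\kappa(\fp)\to K_\fq$. This finite set does not change when $K_\fq$ is enlarged. If $X=\Spec S$ is finite over $R$, we take $K_\fq$ so large that every $\sigma\in E_\fq$ extends to a homomorphism $S\to A_\fq$. This is possible because $X\to\Spec R$ is surjective.

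Let $Y_\fq$ be the fibre product over $A_\fq$ of the base changes of $X$ along all $\sigma\in E_\fq$. It is a proper cover of $A_\fq$.

\begin{lemma}\label{Lbase}
There are a faithfully flat $P$-algebra $B$ and, for each $\fq\in\Sigma$, ideals $\fa_{\fq,1},\dots,\fa_{\fq,n_\fq}$ of $B$ such that:
\begin{enumerate}
\item $\prod_j\fa_{\fq,j}\subset\fq B$;
\item for each $j$ there is a homomorphism of $P$-algebras $\lambda_{\fq,j}\colon A_\fq\to B/\fa_{\fq,j}$ for which $B/\fa_{\fq,j}$ absorbs $Y_\fq$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\operatorname{char}k=0$, let $B$ be the Cohen--Macaulay $A_0$-algebra given by Lemma \ref{L0} for $Y_0$, and let $\fa_{0,1}=0$.

If $\operatorname{char}k=p$, apply Th.~\ref{T3} to generators of the primes in $\Sigma$. Let $B=W(T)$, and let the $\fa_{\fq,j}$ be generated by the factors $\xi_j$ of the generator of $\fq$. Since $A_\fq^+=(P/\fq)^+$, assertion (2) follows from (C).
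\end{proof}

\subsection{}
Put $R'=R\otimes_PB$. This is a faithfully flat $R$-algebra. For $\sigma\in E_\fq$ and $1\le j\le n_\fq$, let $\fn_{\sigma,j}$ be the kernel of the surjection
\[
R'\longrightarrow B/\fa_{\fq,j},\qquad r\otimes b\longmapsto\lambda_{\fq,j}(\sigma(r))\,b .
\]
The map $R\to R'/\fn_{\sigma,j}$ is $\lambda_{\fq,j}\circ\sigma$. By the choice of $Y_\fq$, the $R$-algebra $R'/\fn_{\sigma,j}$ absorbs $X$. If $X=\Spec S$, this map extends to $S$, because $\sigma$ does.

For a minimal prime $\fp\mid\fq$ of $R$, let $i_\fp$ be the inseparable degree of $\kappa(\fp)$ over $\kappa(\fq)$, and put
\[
\mathfrak N_\fp=\prod_{j=1}^{n_\fq}\ \prod_{\substack{\sigma\in E_\fq\\ \ker\sigma=\fp}}\fn_{\sigma,j}^{\,i_\fp},
\qquad
\mathfrak N=\prod_\fp\mathfrak N_\fp^{\,\len(R_\fp)} .
\]
The product $\mathfrak N_\fp$ has $n_\fq[\kappa(\fp):\kappa(\fq)]$ factors. By \eqref{assoc}, $\mathfrak N$ is a product of exactly $e$ ideals of the form $\fn_{\sigma,j}$. It remains to prove that $\mathfrak N=0$.

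\subsection{}
Since $R$ has no embedded primes and $B$ is flat over $P$, the ring $R'$ embeds in $\prod_\fp R_\fp\otimes_PB$. Moreover, $R_\fp\otimes_PB$ is a successive extension of $\len(R_\fp)$ copies of the $R'$-module $\kappa(\fp)\otimes_PB$. So it suffices to show that $\mathfrak N_\fp$ maps to zero in the ring
\[
\Omega=\kappa(\fp)\otimes_PB .
\]

Fix $j$, and put $B_j=\kappa(\fq)\otimes_PB/\fa_{\fq,j}$. Through $\lambda_{\fq,j}$ this is an algebra over $K_\fq=\kappa(\fq)\otimes_PA_\fq$. We have
\[
\Omega/\fa_{\fq,j}\Omega=\big(\kappa(\fp)\otimes_{\kappa(\fq)}K_\fq\big)\otimes_{K_\fq}B_j .
\]
The ring $\kappa(\fp)\otimes_{\kappa(\fq)}K_\fq$ is a product of local artinian rings of length $i_\fp$, each with residue field $K_\fq$. Its maximal ideals $\fm_\sigma$ are indexed by the $\sigma\in E_\fq$ with kernel $\fp$. Thus $\prod_\sigma\fm_\sigma^{i_\fp}=0$.

The image of $\fn_{\sigma,j}$ in $\Omega/\fa_{\fq,j}\Omega$ lies in the kernel of the projection to $B_j$ defined by $\sigma$. That kernel is generated by $\fm_\sigma$. Hence
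\[
\Big(\prod_{\ker\sigma=\fp}\fn_{\sigma,j}^{\,i_\fp}\Big)\Omega\ \subset\ \fa_{\fq,j}\Omega .
\]
We multiply these inclusions over $j$ and use Lemma \ref{Lbase}~(1). This gives $\mathfrak N_\fp\Omega\subset\fq\Omega=0$, and Th.~\ref{T2} is proved. \qed

\section{Nilpotence of the obstruction.}

\subsection{}
The passage from Th.~\ref{T2} to Th.~\ref{T1} rests on two formal lemmas.

\begin{lemma}\label{Lprod}
Let $R'$ be an $R$-algebra, and let $\fn_1,\dots,\fn_r$ be ideals of $R'$ with product zero. Let $n_1,\dots,n_r$ be positive integers with sum $n$.
\begin{enumerate}
\item Let $\iota\colon F\to R$ be a map in $D(R)$. If each composite $F^{\otimes n_j}\to R\to R'/\fn_j$ is zero, then so is $F^{\otimes n}\to R\to R'$.
\item Let $I\subset J$ be ideals of $R$. If $J^{n_j}R'\subset IJ^{n_j-1}R'+\fn_j$ for each $j$, then $J^nR'=IJ^{n-1}R'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $F^{\otimes n_j}\to R'$ lifts to $\fn_j$. So $F^{\otimes n}\to R'$ factors through the multiplication map $\fn_1\Lo_R\cdots\Lo_R\fn_r\to R'$. The source of this map lies in $D^{\le0}$ and its target is a module. It therefore factors through the ordinary tensor product, on which it is zero.

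(2) Let $u_j\in J^{n_j}$. Choose $v_j\in IJ^{n_j-1}R'$ with $u_j-v_j\in\fn_j$. Expanding $\prod_j(u_j-v_j)=0$ and using $I\subset J$, we find that $u_1\cdots u_r\in IJ^{n-1}R'$.
\end{proof}

\begin{lemma}\label{Lker}
Assume that $\iota_X^{\otimes n}=0$, and let $C$ be an $R$-algebra. Then the $n$-th power of the kernel of $C\to H^0(C\Lo_R\RG(X,\cO_X))$ is zero.
\end{lemma}

\begin{proof}
If $z$ is in the kernel, multiplication by $z$ on $C$ factors in $D(C)$ through $C\otimes\iota_X$. Take the tensor product over $C$ of $n$ such factorizations. It shows that multiplication by $z_1\cdots z_n$ factors through $C\otimes\iota_X^{\otimes n}=0$.
\end{proof}

\subsection{}
We now prove Th.~\ref{T1}. The algebra $S$ is the filtered union of its finite $R$-subalgebras, and their spectra surject onto $\Spec R$. Assertions (2) and (3) involve finitely many elements at a time, so we may assume that $S$ is finite over $R$. Then (2) follows from (1) by Lemma \ref{Lker}. It remains to prove (1) and (3).

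The complex $F_X^{\otimes m}$ is bounded above and has finitely generated cohomology. So for every flat $R$-algebra $R'$ we have
\begin{equation}\label{bc}
\Hom_{D(R)}(F_X^{\otimes m},R)\otimes_RR'=\Hom_{D(R)}(F_X^{\otimes m},R').
\end{equation}
The formation of $F_X$ also commutes with flat base change. Hence (1) and (3) can be checked over the completions of $R$ at its maximal ideals. We assume from now on that $R$ is complete and local. We may also assume that $n=\delta(R)$.

Suppose first that $R$ is a domain, so that $n=e(R)$. Take $R'$ and $\fn_1,\dots,\fn_n$ as in Th.~\ref{T2}. For (1), each $F_X\to R'/\fn_j$ is zero. So $F_X^{\otimes n}\to R'$ is zero by Lemma \ref{Lprod}~(1), and $\iota_X^{\otimes n}=0$ by \eqref{bc} and faithful flatness. For (3), take $X=\Spec S$. Each $R'/\fn_j$ is an $S$-algebra, so $JR'\subset IR'+\fn_j$. Lemma \ref{Lprod}~(2) and faithful flatness give $J^n=IJ^{n-1}$.

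In general, choose primes $\fp_1,\dots,\fp_r$ with product zero such that the integers $n_i=e(R/\fp_i)$ have sum $n$. Let $X_i$ be the base change of $X$ to $R/\fp_i$. The map $F_X\to R/\fp_i$ factors through $\iota_{X_i}$. So $F_X^{\otimes n_i}\to R/\fp_i$ factors through $\iota_{X_i}^{\otimes n_i}$, which is zero by the case of domains. In the same way, the case of domains applied to $R/\fp_i\to S/\fp_iS$ gives $J^{n_i}\subset IJ^{n_i-1}+\fp_i$. We conclude by Lemma \ref{Lprod}, with $R'=R$ and $\fn_i=\fp_i$. \qed

\subsection{}
Applied to blow-ups, the theorem gives a Brian\c con--Skoda statement. For $n=1$ it is the classical one for regular rings.

\begin{cor}
Let $R$ be a noetherian ring, let $n\ge\delta(R)$ be an integer, and let $I$ be an ideal generated by $\ell$ elements. Then for all $m\geq1$,
\[
\big(\,\overline{I^{\ell+m-1}}\,\big)^n\subset I^m ,
\]
where the bar denotes integral closure.
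\end{cor}

\begin{proof}
Let $J=\overline{I^{\ell+m-1}}$ and let $Y$ be the blow-up of $J$. By the main theorem of \cite{MMRS}, $J$ maps to zero in $H^0(R/I^m\Lo_R\RG(Y,\cO_Y))$. The same then holds with $Y$ replaced by the proper cover $X=Y\sqcup\Spec R/J$. Apply Th.~\ref{T1}~(1) and Lemma \ref{Lker} with $C=R/I^m$.
\end{proof}

\section{Appendix: optimality.}

By Lemma \ref{Lker}, an element $z\in IS\cap R$ with $z^{n-1}\notin I$ shows that none of the three assertions of Th.~\ref{T1} holds with the exponent $n-1$.

\subsection{All dimensions and multiplicities.}
If $(R,\fm)$ is artinian, $\delta(R)$ is the least $n$ with $\fm^n=0$. This exponent is needed for $S=R/\fm$ and $I=0$. When $\fm$ is principal it equals $e(R)$.

Let now $A$ be any complete regular local ring of dimension $d\ge1$, let $a\in\fm_A\setminus\fm_A^2$, and let $e\ge2$. Put $S=A[t]/(t^e-a)$, $z=at$ and
\[
R=A[z]\cong A[Z]/(Z^e-a^{e+1}).
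\]
Then $R$ is a domain of dimension $d$ and multiplicity $e$. We have $z\in aS$ and $z^{e-1}\notin aR$.

\subsection{Normal rings.}
Let $A$ be as above, with $d\ge2$ and with residue characteristic $p>0$ prime to $e$. Choose a squarefree element $f\in\fm_A^{de}$, and put $R=A[z]/(z^e-f)$. This is a normal domain of multiplicity $e$.

The ideal $I=\fm_AR$ has $d$ generators, and $z\in\overline{I^d}$. Hence $z\in I\widehat{R^+}$ (see \cite[Cor.~C]{MMRS}). Since $p\in I$, we get $z\in IS$ for some finite extension $S$. But $z^{e-1}\notin I$. So the bound is attained by normal rings as well.

\subsection{Embedded primes.}
The ring $R=k[[x,y]]/(xy,y^n)$ has multiplicity $1$. Taking $S=R/yR$, $I=0$ and $z=y$ shows that the exponent is at least $n$. Thus the multiplicity alone gives no bound without unmixedness. Here $y\,\fm^{n-1}=0$, so $\delta(R)\leq n$, and the bound of Th.~\ref{T1} is again attained.

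\subsection{The Loewy length.}
In view of the artinian case, one might hope to replace the multiplicity of a Cohen--Macaulay ring by the least $n$ such that $\fm^n$ lies in a parameter ideal. This is false.

Let $R=k[[t^3,t^7,t^{11}]]\subset S=k[[t]]$. Then $\fm^2=t^3\fm$. For $I=t^6R$ and $z=t^7$ we have $z\in IS$. But $z^2\notin I$, because $t^8\notin R$. The exponent $e(R)=3$ is therefore needed.

\end{document}
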